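\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\def\rr{\mathbb R}
\def\zz{\mathbb Z}
\def\nn{\mathbb N}
\def\sph{\mathbb S}
\def\one{\mathbf 1}
\def\ls{\lesssim}
\def\sgn{\operatorname{sgn}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Weak Hardy Spaces and the Method of Rotations: Endpoint Boundedness of Planar Calder\'on--Zygmund Operators with Integrable Kernels
\footnotetext{2020 \emph{Mathematics Subject Classification}. Primary 42B20; Secondary 42B30, 42B25, 42B15.
\endgraf\emph{Key words and phrases}. weak Hardy space, rough kernel, method of rotations, directional Hilbert transform, homogeneous multiplier.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
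\maketitle

\begin{abstract}
Let $\Omega$ be an integrable function on the unit circle with mean value zero, whose even part belongs to $H^1(\sph^1)$. Every odd integrable function is allowed. This article proves that the singular integral with kernel $\Omega(x/|x|)|x|^{-2}$ is bounded from the Hardy space $H^1(\rr^2)$ to the weak Hardy space $WH^1(\rr^2)$ and to weak $L^1$. This gives an endpoint estimate for the whole class of planar kernels covered by the method of rotations, without the usual $L\log L$ hypothesis. The target is optimal in the Lorentz scale. The result follows from a stronger one: Hilbert transforms of $H^1$ functions, taken in arbitrary directions, can be added in $WH^1(\rr^2)$ with no logarithmic loss. The same holds for all homogeneous Fourier multipliers of bounded variation on the circle.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s1}

Hardy spaces replace Lebesgue spaces in the theory of singular integrals when $p\le1$, provided that the kernel is smooth enough. When the smoothness is critical, the target has to be enlarged to a weak Hardy space. The space $WH^1$ was introduced by Fefferman and Soria \cite{FSo}. Liu \cite{Liu} showed that convolutional $\delta$-type Calder\'on--Zygmund operators on $\rr^d$ map $H^p$ to $WH^p$ at the critical index $p=d/(d+\delta)$. Zhang, Wang, Yang and Yuan \cite{ZWYY} extended this to the Hardy spaces built on ball quasi-Banach function spaces. These results rest on a pointwise decay estimate for the image of one atom, and hence on the smoothness of the kernel.

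This article concerns kernels with no smoothness at all. For $\Omega\in L^1(\sph^{d-1})$ with mean value zero, let
$$
T_\Omega f(x):=\mathrm{p.v.}\int_{\rr^d}\frac{\Omega(z/|z|)}{|z|^d}f(x-z)\,dz .
$$
Calder\'on and Zygmund \cite{CZ} observed that, for odd $\Omega$, this operator is an average of directional Hilbert transforms, and so is bounded on $L^p$ for $p\in(1,\infty)$. Connett \cite{Con} and Ricci and Weiss \cite{RW} extended the conclusion to $\Omega\in H^1(\sph^{d-1})$. Thus the \emph{method of rotations} covers all integrable $\Omega$ whose even part lies in $H^1(\sph^{d-1})$.

The method gives no weak type estimate at $p=1$, because weak $L^1$ is not normable. Summing in this space costs a logarithm \cite{SNW}, and an average over infinitely many directions is out of control. Endpoint results have therefore required further assumptions. After work of Christ \cite{Ch} and Hofmann \cite{Ho}, the weak type $(1,1)$ for $\Omega\in L\log L$ was proved by Christ and Rubio de Francia \cite{CR} in the plane and by Seeger \cite{Se} in all dimensions. Under the same hypothesis, Seeger and Tao \cite{ST} proved that $T_\Omega$ maps $H^1$ to the Lorentz space $L^{1,2}$. Stefanov \cite{Sv} treated a special class of sums of $H^1(\sph^1)$ atoms, and Sj\"ogren and Soria \cite{SS} treated radial $f$. The weak type $(1,1)$ problem for general $\Omega\in H^1(\sph^{d-1})$ is attributed to Stein; see \cite{CLW} and the survey \cite{GS}. For recent work on the related rough maximal operators, see \cite{CJ,YYZ}. We know of no earlier weak type estimate on $H^1$ which is valid for all odd integrable kernels, or for all kernels in $H^1(\sph^1)$.

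In this article, we prove such an estimate in the plane. If $\Omega_o$ and $\Omega_e$ are the odd and the even parts of $\Omega$, then
\begin{equation}\label{main1}
\|T_\Omega f\|_{WH^1(\rr^2)}\le C\left[\|\Omega_o\|_{L^1(\sph^1)}+\|\Omega_e\|_{H^1(\sph^1)}\right]\|f\|_{H^1(\rr^2)},
\end{equation}
and the same bound holds in weak $L^1$ (see Theorem \ref{ThCZ} below). In contrast with the theorem of Seeger and Tao, no space $L^{1,q}$ with $q<\infty$ can serve as the target (see Proposition \ref{Prsharp} below).

The reason for \eqref{main1} is that the logarithmic loss in the method of rotations does not occur on $H^1(\rr^2)$. Let $T_m$ be the Fourier multiplier operator with symbol $m$. Our main result, Theorem \ref{Thmain} below, states that
\begin{equation}\label{main2}
\Big\|\sum_jT_{m_j}f_j\Big\|_{WH^1(\rr^2)}\le C\sum_j\|m_j\|_{BV(\sph^1)}\|f_j\|_{H^1(\rr^2)}
\end{equation}
for any symbols $m_j$ which are homogeneous of degree zero. In particular, the $T_{m_j}$ may be Hilbert transforms in arbitrary directions, each acting on its own function. These results are planar and concern data in $H^1$. We make no assertion about data in $L^1$, higher dimensions, or maximal truncations.

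The remainder of the article is arranged as follows.

Section \ref{s2} collects classical facts on weak Hardy spaces, atoms and Carleson measures.

In Section \ref{s3}, we prove a covering theorem for fields of directions which are constant on vertical intervals of varying lengths. It provides one small exceptional set off which suitable families of tubes have controlled overlap, \emph{simultaneously for all widths}. The proof combines the selection of Lacey and Li \cite{LL2} for the Lipschitz Kakeya maximal function with the counting argument of Bateman \cite{Ba} for fields depending on one variable.

In Section \ref{s4}, we study the adjoint of the Hilbert transform along such a field at one frequency. Lacey and Li \cite{LL1} proved a weak $L^2$ bound at one frequency for all measurable fields, and the strong $L^2$ bound is false in general. We recover the strong bound off the exceptional set of Section \ref{s3}, which allows the frequencies to be summed in $\ell^2$. The sorting by density comes from the proofs of Carleson's theorem by Fefferman \cite{Fe} and by Lacey and Thiele \cite{LT}. Proposition \ref{Prdec}(i) is a dual form of the estimate of \cite{LL1}; we prove it directly because we need the accompanying decomposition. The idea of an exceptional set independent of the frequency is taken from Bateman and Thiele \cite{BT}.

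In Section \ref{s5}, we slide each atom along its own direction, widest atom first, until the atoms become disjoint. This turns an arbitrary sum of directional Hilbert transforms into the operator of Section \ref{s4}. The step is in the spirit of the exceptional sets of Christ \cite{Ch}, and of the argument by which Vinogradov \cite{Vi} derived a weak $L^1$ estimate from Carleson's theorem.

Section \ref{s6} contains the proofs of \eqref{main2} and \eqref{main1}, and the sharpness of the target.

We end with some notation. We write $A\ls B$ or $A=O(B)$ if $|A|\le CB$, with $C$ depending only on the auxiliary functions fixed in Section \ref{s2}. Points of $\rr^2$ are written as $(t,y)$ or $p=(t_p,y_p)$. The symbol $M$ denotes the uncentered Hardy--Littlewood maximal operator, and $M_y$ its one-dimensional version in the variable $y$. For an interval $T$, the concentric interval of length $c|T|$ is $cT$. A \emph{line} is an affine function $\ell:\rr\to\rr$, with slope $\ell'$. We put
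$$
d_T(\ell_1,\ell_2):=\sup_T|\ell_1-\ell_2|,\qquad\text{so that}\quad d_{cT}\le c\,d_T\quad\text{for } c\ge1 .
$$
We fix three shifted dyadic grids on $\rr$ such that every bounded interval $T$ lies in an interval of one of them of length at most $6|T|$.

\section{Preliminaries}\label{s2}

In this section, we record three consequences of classical results.

\subsection{Weak Hardy spaces}

Let $\|F\|_{WL^1}:=\sup_{\alpha>0}\alpha|\{|F|>\alpha\}|$. The space $WH^1(\rr^2)$ consists of the tempered distributions whose grand maximal function belongs to $WL^1$. By \cite[Theorems 3.2 and 3.3]{ZWYY} with $X=L^1$, one obtains an equivalent quasi-norm from the radial maximal function of one Schwartz function with non-zero integral. For $F\in L^2$, one may also use the non-tangential maximal function $\mathcal NF$ of the Poisson integral. Let $R_1$ and $R_2$ be the Riesz transforms.

\begin{lemma}\label{LeRiesz}
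For any $F\in L^2(\rr^2)$,
$$\|F\|_{WH^1}\ls\|F\|_{WL^1}+\|R_1F\|_{WL^1}+\|R_2F\|_{WL^1}.$$
\end{lemma}

\begin{proof}
We may assume that $F$ is real. Let $\mathbf F:=(F,R_1F,R_2F)$. By the theorem of Stein and Weiss, the square root of the length of the Poisson integral of $\mathbf F$ is subharmonic. It is bounded in $L^4$ on horizontal planes, and is therefore dominated by the Poisson integral of $|\mathbf F|^{1/2}$; see \cite[Chapter VII, \S3]{St}. Hence $\mathcal NF\ls[M(|\mathbf F|^{1/2})]^2$. The lemma follows because $M$ is bounded on weak $L^2$.
\end{proof}

\subsection{Atoms}

Fix a real even function $\phi$ which is the fourth derivative of a function in $C_c^\infty((-1,1))$ and satisfies $\int_0^\infty\widehat\phi(w)^4\,dw/w=1$. Let $\phi_w:=w^{-1}\phi(\cdot/w)$ for $w>0$. By Plancherel's theorem,
\begin{equation}\label{synth}
\Big\|\int_0^\infty\phi_w*F_w\,\frac{dw}w\Big\|_{L^2(\rr)}^2\ls\int_0^\infty\|F_w\|_{L^2(\rr)}^2\,\frac{dw}w .
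\end{equation}

\begin{definition}\label{Deatom}
An \emph{atom} associated with a bounded interval $Y$ is a function
$$a=\int_0^\infty\phi_w*\phi_w*A(\cdot,w)\,\frac{dw}w,$$
where $A$ vanishes outside $Y\times[w_0,|Y|]$ for some $w_0>0$, and $\iint|A|^2\,dy\,dw/w\le|Y|$.
\end{definition}

Such an atom vanishes outside $5Y$, and \eqref{synth} gives $\|a\|_{L^1}\ls|Y|$.

\begin{lemma}\label{Leatom}
Every $g\in H^1(\rr)$ is the limit in $L^1(\rr)$ of finite sums $\sum_i\lambda_ia_i$, where $\lambda_i>0$, $a_i$ is an atom associated with $Y_i$, and $\sum_i\lambda_i|Y_i|\ls\|g\|_{H^1(\rr)}$.
\end{lemma}

\begin{proof}
We may assume that $g\in L^2$. The function $A(y,w):=\phi_w*\phi_w*g(y)$ has norm $O(\|g\|_{H^1})$ in the tent space $T^1_2$. By the atomic decomposition of Coifman, Meyer and Stein \cite{CMS}, $A$ is a sum of disjointly supported functions $\lambda_iA_i$ such that $A_i$ vanishes outside $Y_i\times(0,|Y_i|]$,
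$$\iint|A_i|^2\,\frac{dy\,dw}w\le|Y_i|\quad\text{and}\quad\sum_i\lambda_i|Y_i|\ls\|g\|_{H^1}.$$
Insert this into the formula $g=\int_0^\infty\phi_w*\phi_w*A(\cdot,w)\,dw/w$. By \eqref{synth}, the resulting series converges to $g$ in $L^2$, and it converges absolutely in $L^1$. Now keep finitely many terms and discard the small values of $w$.
\end{proof}

\subsection{Carleson measures}

For a function $\Psi$ other than $\phi$, and $k\in\zz$, we write $\Psi_k:=2^{-k}\Psi(2^{-k}\cdot)$. Fix a real odd smooth function $\psi$, supported in $\{1/4\le|t|\le1\}$, such that $\sum_{k\in\zz}\psi_k(t)=1/t$ for $t\ne0$. Let $P(t):=(1+t^2)^{-1}$. For any fixed $c>0$,
\begin{equation}\label{pois}
\sum_{j\ge k}2^{k-2j}\one_{\{|t|\le c2^j\}}\ls P_k(t).
\end{equation}
If $\Psi\in C_c^\infty(\rr)$ has mean value zero, then the maximal singular integral
$$\Psi^*h:=\sup_{j_1\le j_2}\Big|\sum_{j=j_1}^{j_2}\Psi_j*h\Big|$$
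is bounded on $L^r(\rr)$ for $r\in(1,\infty)$.

\begin{lemma}\label{LeCar}
Let $\Psi$ be as above. Let $\nu$ be a complex measure on $\rr\times\zz$, of total variation $\|\nu\|$, such that $|\nu|(\{(t,k):t\in J,\ 2^k\le|J|\})\le\delta|J|$ for every interval $J$. Then the functions
$$
\int P_k(s-t)\,d|\nu|(t,k)\quad\text{and}\quad
\sup_{j_1\le j_2}\Big|\sum_{j=j_1}^{j_2}\int_{\{k\le j\}}\Psi_j(s-t)\,d\nu(t,k)\Big|
$$
of $s$ have $L^2(\rr)$ norm $O(\delta^{1/2}\|\nu\|^{1/2})$, with a constant depending on $\Psi$.
\end{lemma}

\begin{proof}
Carleson's embedding theorem gives $\int|P_k*h(t)|^2\,d|\nu|\ls\delta\|h\|_{L^2}^2$. The first bound follows by duality and the Cauchy--Schwarz inequality.

Take $\theta\in C_c^\infty((-1,1))$ with integral $1$, and let $g:=\int\theta_k(\cdot-t)\,d\nu(t,k)$. For $j\ge k$, the function $\Psi_j-\Psi_j*\theta_k$ is $O(2^{k-2j})$ and is supported where $|t|\ls2^j$. For $j<k$, the function $\Psi_j*\theta_k$ is $O(2^{j-2k})$ and is supported where $|t|\ls2^k$. By \eqref{pois}, the second function is therefore at most $\Psi^*g$ plus a multiple of the first. Since $|g|$ is also dominated by the first function, the lemma is proved.
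\end{proof}

\section{A covering theorem for slope fields}\label{s3}

In this section, we construct the exceptional set. Here and in Section \ref{s4}, two numbers $L\in\nn$ and $w_0>0$ are fixed. They serve only to make the selections finite, and no constant depends on them. An interval is \emph{admissible} if its length is $2^k$ for some integer $k\ge-L$.

\begin{definition}\label{Defield}
A \emph{slope field} is a bounded set $U\subset\rr^2$, given as a finite disjoint union of sets
$$U_i=\{(t,y):\ t\in D_i,\ y-u_it\in Y_i\},$$
where $D_i$ is a finite union of intervals, $Y_i$ is an interval and $u_i\in\rr$. For $p\in U_i$, let
$$u(p):=u_i,\qquad\omega(p):=|Y_i|,\qquad\ell_p(t):=y_p+u(p)(t-t_p).$$
A \emph{tube} is a set $R=\{(t,y):t\in T_R,\ |y-\ell_R(t)|\le v_R\}$, where $T_R$ is admissible, $\ell_R$ is a line and $v_R\ge w_0$. We call $|T_R|$ its \emph{length} and $v_R$ its \emph{width}. For $\eta\in(0,1)$, let
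$$V_\eta(R):=\{p\in U:\ t_p\in T_R,\ \omega(p)\ge\eta v_R,\ d_{T_R}(\ell_p,\ell_R)\le v_R\}\subset R.$$
Finally, a measurable set $\Gamma$ is \emph{$v$-close} to a set $Z$ if, for every $(t,y)\in\Gamma$, there is $(t,z)\in Z$ with $|z-y|\le v$.
\end{definition}

\begin{theorem}\label{Thcov}
Let $U$ be a slope field and $\eta\in(0,1)$. There is a set $X_\eta$, with $|X_\eta|\ls\eta|U|$, which has the following property for every $v\ge w_0$. Let $\mathcal R$ be a finite family of tubes of width $v$ whose intervals belong to one dyadic grid. Assume that there are pairwise disjoint sets $V_R\subset V_\eta(R)$ with $|V_R|\ge\eta|R|$. Then, for any $\Gamma$ which is $v$-close to $\rr^2\setminus X_\eta$,
$$\int_\Gamma\Big(\sum_{R\in\mathcal R}\one_R\Big)^8\ls\eta^{-56}\sum_{R\in\mathcal R}|R|.$$
\end{theorem}

\begin{proof}
Write $V:=V_\eta$, and call a tube $R$ \emph{dense} if $|V(R)|\ge\eta|R|$.

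\emph{Step 1. The exceptional set.} We select dense tubes of all widths, one at a time. At each stage, we take a longest dense tube $F$ for which at least half of $V(F)$ lies outside the sets $V(F')$ of the tubes $F'$ selected earlier. Dense tubes have bounded length, and each stage uses up a portion of $U$ of measure at least $\eta w_02^{-L}$. Hence the process stops. Below, $F$ always denotes a selected tube. We have $\sum_F|F|\le2\eta^{-1}|U|$.

Say that $F$ \emph{serves} $R$ if $|T_F|\ge|T_R|$ and $V(F)\cap V(R)\ne\emptyset$. By the selection rule, for every dense $R$, the sets $V(F)$ of the tubes serving $R$ cover at least half of $V(R)$. If $F$ serves $R$, then comparison with $\ell_p$ for a common point $p$ gives
\begin{equation}\label{serve}
T_R\subset3T_F\quad\text{and}\quad d_{T_R}(\ell_R,\ell_F)\le v_R+3v_F .
\end{equation}
Let
$$F^*:=\{(t,y):t\in3T_F,\ |y-\ell_F(t)|\le6v_F\}$$
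and $X_\eta:=\{M_y(\sum_F\one_{F^*})>\eta^{-2}\}$. By the maximal theorem, $|X_\eta|\ls\eta|U|$.

Fix $v$ and $\Gamma$. Call $F$ \emph{wide} if $v_F>v$, and \emph{thin} otherwise. For $x=(t,y)\in\Gamma$,
$$\sum_F\int_{y-11v}^{y+11v}\one_{F^*}(t,z)\,dz\le22v\eta^{-2}.$$
Suppose that $F$ serves a tube of width $v$ containing $x$. By \eqref{serve}, $|y-\ell_F(t)|\le2v+3v_F$. Thus the corresponding integral is at least $2v$ if $F$ is wide, and equals $12v_F$ if $F$ is thin. Among the $F$ which serve some tube of width $v$ containing $x$, we therefore have
\begin{equation}\label{count}
\#\{F\text{ wide}\}\le11\eta^{-2}\quad\text{and}\quad\sum_{F\text{ thin}}v_F\le2v\eta^{-2}.
\end{equation}

\emph{Step 2. Separated families.} Assume in this step that $\mathcal R$ is \emph{separated}, which means that $d_{T_R}(\ell_R,\ell_{R'})>8v$ whenever $R\ne R'$ and $T_R\subset T_{R'}$. Let $N:=\sum_{R\in\mathcal R}\one_R$. We show that
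\begin{equation}\label{sep}
\int_\Gamma N^8\ls\eta^{-48}\sum_{R\in\mathcal R}|R|.
\end{equation}
We may assume that every $R\in\mathcal R$ meets $\Gamma$.

Say that $R$ is of the \emph{first kind} if the sets $V(F)$ of the thin tubes serving $R$ cover at least a quarter of $V(R)$. Since $|V(F)\cap V(R)|\le2v_F|T_R|$, the widths of these thin tubes then add up to at least $\eta v/4$. Two tubes of $\mathcal R$ with a common point have nested intervals. By \eqref{serve} and separation, no thin tube serves both. Hence, by \eqref{count}, each point of $\Gamma$ lies in at most $8\eta^{-3}$ tubes of the first kind.

The remaining tubes are of the \emph{second kind}. For such a tube $R$, by \eqref{count}, there is a wide tube $F(R)$ serving $R$ with $|V(R)\cap V(F(R))|\gtrsim\eta^3|R|$. Let
$$\Theta_F(s):=\{u(p):\ p\in V(F),\ t_p=s\}.$$
These slopes come from disjoint vertical intervals of length at least $\eta v_F$, all of which meet one interval of length $2v_F$. Thus $\#\Theta_F(s)\ls\eta^{-1}$.

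By a \emph{tile} we mean a rectangle $T\times I$ of area $v$, where $T$ is an admissible interval of our grid and $v^{-1}I$ is a standard dyadic interval. Write $T\times I\le T'\times I'$ if $T\subset T'$ and $I'\subset I$. Intersecting tiles are comparable. Call $T\times I$ \emph{$F$-heavy} if
$$|\{s\in T:\ \Theta_F(s)\cap I\ne\emptyset\}|\ge c\eta^3|T|,$$
where $c$ is a small absolute constant. On $V(R)$ we have $|u(p)-\ell_R'|\le2v/|T_R|$. By the pigeonhole principle, each $R$ of the second kind has an $F(R)$-heavy tile $T_R\times I_R$, with all points of $I_R$ within $3v/|T_R|$ of $\ell_R'$.

If two such tubes have a common point, then $I_R\cap I_{R'}=\emptyset$. Indeed, suppose otherwise, with $T_R\subset T_{R'}$. Then the two lines differ by at most $2v$ at one point of $T_R$, and their slopes differ by at most $6v/|T_R|$. This contradicts separation.

For $R$ of the second kind, consider the maximal elements among the $F(R)$-heavy tiles $T\times I$ with $T\subset T_R$. Let $N_R(t)$ be the number of these for which $t\in T$. They are pairwise disjoint, so, for every interval $J$,
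$$\sum_{T\times I\text{ maximal},\ T\subset J}|T|\ls\eta^{-3}\int_J\#\Theta_{F(R)}(s)\,ds\ls\eta^{-4}|J|.$$
Expanding the eighth power and using this bound repeatedly, we obtain $\int N_R^8\ls\eta^{-32}|T_R|$.

Now let $(t,y)\in\Gamma$. Group the tubes of the second kind containing this point according to $F(R)$. By \eqref{count}, there are at most $11\eta^{-2}$ groups. If $R$ is a longest member of a group, then the tiles of the members lie below distinct maximal tiles counted by $N_R(t)$, because their intervals $I$ are disjoint. Therefore
$$N(t,y)^8\ls\eta^{-24}N(t,y)+\eta^{-16}\sum_{R\text{ of the second kind}}\one_R(t,y)N_R(t)^8 .$$
Integration gives \eqref{sep}.

\emph{Step 3. General families.} Let $h\ge0$ vanish outside $\Gamma$, with $\|h\|_{L^{8/7}}=1$. For $\alpha>0$, let $\mathcal R_\alpha:=\{R\in\mathcal R:\int_Rh>\alpha|R|\}$. Go through $\mathcal R_\alpha$ in order of decreasing length, and keep a tube if the kept family remains separated. Let $S$ be the sum of the areas of the kept tubes. By \eqref{sep} and H\"older's inequality, $\alpha S\ls\eta^{-6}S^{1/8}$.

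Every tube of $\mathcal R_\alpha$ lies in the tube obtained from a kept one by increasing its width to $9v$. Since the sets $V_R$ are disjoint,
$$\sum_{R\in\mathcal R_\alpha}|R|\le9\eta^{-1}S\ls(\eta^{7}\alpha)^{-8/7}.$$
With $\Sigma:=\sum_{R\in\mathcal R}|R|$, it follows that
$$\int h\sum_{R\in\mathcal R}\one_R=\int_0^\infty\sum_{R\in\mathcal R_\alpha}|R|\,d\alpha\ls\int_0^\infty\min\{\Sigma,(\eta^7\alpha)^{-8/7}\}\,d\alpha\ls\eta^{-7}\Sigma^{1/8}.$$
By duality, Theorem \ref{Thcov} is proved.
\end{proof}

\section{Decompositions at a single frequency}\label{s4}

In this section, we prove an $L^2$ estimate off an exceptional set which does not depend on the frequency. Let $U$ be a slope field. For $p\in U$, let $K(p)$ be a possibly empty set of consecutive integers in $[-L,L]$, the same for all $p$ in one $U_i$. For $w\ge w_0$, define
\begin{equation}\label{Gw}
\mathcal G_wb(t,y):=\int_Ub(p)\sum_{k\in K(p)}\psi_k(t-t_p)\,\phi_w(y-\ell_p(t))\,dp .
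\end{equation}

\begin{theorem}\label{ThL2}
There is a set $X$, with $|X|\ls|U|$, such that
$$\|\mathcal G_wb\|_{L^2(\Gamma)}\ls\|b\|_{L^2}$$
for every $w\ge w_0$, every $b\in L^2$ vanishing outside $\{p\in U:\omega(p)\ge w\}$, and every $\Gamma$ which is $w$-close to $\rr^2\setminus X$.
\end{theorem}

The proof uses the following decomposition. Let $\eta_n:=8^{-n-4}$.

\begin{proposition}\label{Prdec}
Let $E\subset\{p\in U:\omega(p)\ge w\}$ be measurable and $|b|\le\one_E$. Then there are finite decompositions $\mathcal G_wb=\sum_{n\ge1}G_n$ and $G_n=\sum_{\tau\in\mathcal T_n}G_\tau$ with the following properties.
\begin{itemize}
\item[\rm(i)] $\|G_n\|_{L^2}^2\ls2^{-n/2}|E|$.
\item[\rm(ii)] For $\tau\in\mathcal T_n$, the function $G_\tau$ vanishes outside a tube $R_\tau$ of width $36\cdot2^nw$ whose interval belongs to one of the three grids, and $\|G_\tau\|_{L^8}^8\ls2^{16n}|R_\tau|$.
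\item[\rm(iii)] There are pairwise disjoint sets $V_\tau\subset E\cap V_{\eta_n}(R_\tau)$, $\tau\in\mathcal T_n$, with $|V_\tau|\ge\eta_n|R_\tau|$.
\end{itemize}
\end{proposition}

We first define the functions $G_n$ and prove two lemmas. By dilating in $y$, we may assume that $w=1$. We may also assume that $|E|>0$. For $p\in E$, $k\in\zz$ and a line $\ell$, let
$$T_k(p):=[t_p-2^k,t_p+2^k],\qquad\Phi_{p,k}(t,y):=\psi_k(t-t_p)\phi(y-\ell_p(t))$$
and
$$d_k(p,\ell):=d_{T_k(p)}(\ell_p,\ell)=|y_p-\ell(t_p)|+2^k|u(p)-\ell'|.$$
For $n\ge1$ and an open admissible interval $T$, let
$$E_n(T,\ell):=\{p\in E:\ t_p\in T,\ d_T(\ell_p,\ell)\le2^n\}.$$
Call $(T,\ell)$ \emph{$n$-dense} if $|E_n(T,\ell)|\ge4^{-n}|T|$. Call $(p,k)$ \emph{$n$-covered} if $T_k(p)\subset T$ and $d_k(p,\ell)<2^n$ for some $n$-dense $(T,\ell)$. By convention, nothing is $0$-covered.

Being $n$-covered is an open condition on $(p,u(p))$, so it is measurable. It persists when $k$ decreases or $n$ increases. For large $n$, it holds for all $p\in E$ and $k\le L$. Hence the sets
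$$K_n(p):=\{k\in K(p):\ (p,k)\text{ is $n$-covered but not $(n-1)$-covered}\}$$
consist of consecutive integers and partition $K(p)$. We define
\begin{equation}\label{Gn}
G_n:=\int_Eb(p)\sum_{k\in K_n(p)}\Phi_{p,k}\,dp .
\end{equation}
Fix $n$, and let $E':=\{p\in E:K_n(p)\ne\emptyset\}$. For $p\in E'$, let
$$a(p):=\min K_n(p)\quad\text{and}\quad W_\ell(p):=[1+d_{a(p)}(p,\ell)]^{-3}.$$
For an interval $J$, let $B(J):=\{p\in E':t_p\in J,\ 2^{a(p)}\le|J|\}$.

\begin{lemma}\label{Lepack}
For any line $\ell$ and any interval $J$, one has $\int_{B(J)}W_\ell(p)\,dp\ls4^{-n}|J|$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of $p\in B(J)$ with $d_{a(p)}(p,\ell)<2^{n-1}/5$. Off $Z$ we have $W_\ell(p)\ls(2^n+|y_p-\ell(t_p)|)^{-3}$, and the integral of this over $J\times\rr$ is $O(4^{-n}|J|)$. It remains to show that $|Z|\ls4^{-n}|J|$. This is clear if $n=1$ or $Z=\emptyset$.

Otherwise, partition $\rr$ into the maximal dyadic intervals $I$ such that the closure of $3I$ contains no $T_{a(p)}(p)$ with $p\in Z$. By maximality, the open interval $8I$ contains $T_{a(p_0)}(p_0)$ for some $p_0\in Z$. Since $(p_0,a(p_0))$ is not $(n-1)$-covered, the pair $(8I,\ell)$ is not $(n-1)$-dense.

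If $p\in Z$ and $t_p\in I$, then $|I|<2^{a(p)}\le|J|$, and hence
$$d_{8I}(\ell_p,\ell)\le5d_{a(p)}(p,\ell)\le2^{n-1}.$$
So these points lie in $E_{n-1}(8I,\ell)$, which has measure $O(4^{-n}|I|)$. Only intervals $I\subset3J$ occur, and summation over them proves the lemma.
\end{proof}

\begin{lemma}\label{Lemom}
Let $\rho$ be $\phi$ or $(\phi*\phi)'$. Let $p\in E'$, $k\in K_n(p)$ and $j\ge k$. Let $\chi$ be smooth, with $|\chi^{(i)}|\ls2^{-j(i+1)}$ for $0\le i\le4$. For a line $\ell$, put $\Delta:=\ell_p-\ell$ and $\gamma_k:=\min\{2^k|\Delta'|,(2^k|\Delta'|)^{-1}\}$. Then
\begin{align}\label{mom}
\int\psi_k(t-t_p)\rho(\Delta(t))\chi(t)\,dt
&=\one_{\{2^k|\Delta'|\le1\}}\,\rho(\Delta(t_p))\int\psi_k(t-t_p)\chi(t)\,dt\\
&\quad+c_k\chi(t_p)+O\big(2^{k-2j}\gamma_kW_\ell(p)\big),\nonumber
\end{align}
where $c_k:=\int\psi_k(t-t_p)\rho(\Delta(t))\,dt=O(\gamma_kW_\ell(p))$.
\end{lemma}

\begin{proof}
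Note that $[1+d_k(p,\ell)]^{-3}\le W_\ell(p)$. Suppose first that $2^k|\Delta'|\le1$. On $T_k(p)$, the difference $\rho(\Delta(t))-\rho(\Delta(t_p))$ is $O(\gamma_k)$, and it vanishes unless $d_k(p,\ell)\le4$. Also $\chi(t)-\chi(t_p)=O(2^{k-2j})$ there. Both assertions follow because $\int\psi_k=0$.

Suppose next that $2^k|\Delta'|>1$. The integrals vanish unless $1+d_k(p,\ell)\ls2^k|\Delta'|$. The fourth derivatives of $\psi_k(\cdot-t_p)$ and of $\psi_k(\cdot-t_p)[\chi-\chi(t_p)]$ have $L^1$ norms $O(2^{-4k})$ and $O(2^{-4k}2^{k-2j})$, respectively. Since $\rho$ is the fourth derivative of a bounded function, four integrations by parts give the factor $(2^k|\Delta'|)^{-4}\ls\gamma_kW_\ell(p)$. This proves the lemma.
\end{proof}

We have $\sum_k\gamma_k\ls1$. In the first term on the right of \eqref{mom}, the coefficient of the integral is $O(W_\ell(p))$ and the integral is $O(2^{k-2j})$. Thus, if $\chi$ is also supported in an interval of length $2^{j+1}$, the two lemmas give
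\begin{equation}\label{single}
\int_{E'}\sum_{k\in K_n(p),\,k\le j}\Big|\int\psi_k(t-t_p)\rho(\ell_p(t)-\ell(t))\chi(t)\,dt\Big|\,dp\ls4^{-n}
\end{equation}
for every line $\ell$.

\begin{proof}[Proof of Proposition \ref{Prdec}]
\emph{Step 1. The families $\mathcal T_n$.} Select $n$-dense pairs $\tau=(T_\tau,\ell_\tau)$ one at a time, each as long as possible, so that the sets $V_\tau:=E_n(T_\tau,\ell_\tau)$ are disjoint. The process stops and gives a finite family $\mathcal T_n$ with
\begin{equation}\label{tops}
\sum_{\tau\in\mathcal T_n}|T_\tau|\le4^n|E|.
\end{equation}
For any $n$-dense $(T,\ell)$, the set $E_n(T,\ell)$ meets some $V_\tau$ with $|T_\tau|\ge|T|$. Then $T\subset3T_\tau$ and $d_T(\ell,\ell_\tau)\le4\cdot2^n$. For $q\in E'$, apply this to a pair which covers $(q,\max K_n(q))$. In this way we partition $E'$ into measurable sets $E_\tau$ such that
\begin{equation}\label{tree}
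T_j(q)\subset3T_\tau\quad\text{and}\quad d_j(q,\ell_\tau)\le5\cdot2^n\qquad(q\in E_\tau,\ j\in K_n(q)).
\end{equation}
For $q\in E_\tau$, put $z_q:=y_q-\ell_\tau(t_q)$ and $\sigma_q:=u(q)-\ell_\tau'$. By \eqref{tree},
\begin{equation}\label{geom}
|z_q|\le5\cdot2^n\quad\text{and}\quad\sum_{j\in K_n(q)}2^j|\sigma_q|\ls2^n .
\end{equation}
Define $G_\tau$ by \eqref{Gn} with $E$ replaced by $E_\tau$.

\emph{Step 2. Proof of {\rm(ii)} and {\rm(iii)}.} Choose an interval of one of the three grids which contains $3T_\tau$ and has length at most $18|T_\tau|$. Let $R_\tau$ be the tube with this interval, with the line $\ell_\tau$ and with width $36\cdot2^n$. Its interval lies in $36T_\tau$, so $V_\tau\subset V_{\eta_n}(R_\tau)$. Moreover $|R_\tau|\le1296\cdot2^n|T_\tau|$, which gives (iii).

By \eqref{tree}, $G_\tau$ vanishes outside $R_\tau$. On the line $y=\ell_\tau(t)+z$,
$$\Phi_{q,j}(t,y)=\psi_j(t-t_q)\left[\phi(z-z_q)+O(2^j|\sigma_q|)\right].$$
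Thus, for $h\in L^{8/7}(\rr)$, by \eqref{geom},
\begin{align*}
\Big|\int G_\tau(t,\ell_\tau(t)+z)h(t)\,dt\Big|&\ls\int_{E_\tau}[\psi^*h(t_q)+2^nMh(t_q)]\,dq\\
&\ls4^n|T_\tau|^{1/8}\|h\|_{L^{8/7}}.
\end{align*}
Duality and integration in $z$ give (ii).

\emph{Step 3. Freezing the direction.} We turn to (i). Let $\sum^*_{k\le j}$ denote a sum in which the term $k=j$ has weight $1/2$. By symmetry, $\|G_n\|_{L^2}^2=2\operatorname{Re}\mathrm I$, where
$$\mathrm I:=\sum_\tau\int_{E_\tau}\overline{b(q)}\sum_{j\in K_n(q)}\int_{E'}b(p)\sum\nolimits^*_{k\in K_n(p),\,k\le j}\langle\Phi_{p,k},\Phi_{q,j}\rangle\,dp\,dq$$
and
$$\langle\Phi_{p,k},\Phi_{q,j}\rangle=\int\psi_k(t-t_p)\psi_j(t-t_q)(\phi*\phi)(\ell_p(t)-\ell_q(t))\,dt .$$
For $q\in E_\tau$, turn the line $\ell_q$ about $q$ until its slope is $\ell_\tau'$. The derivative of the last integral with respect to this slope is $2^j$ times an integral as in \eqref{single}, with $\rho=(\phi*\phi)'$ and $\chi(t)=-2^{-j}(t-t_q)\psi_j(t-t_q)$. By \eqref{single} and \eqref{geom}, this changes $\mathrm I$ by
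$$O\Big(4^{-n}\int_{E'}\sum_{j\in K_n(q)}2^j|\sigma_q|\,dq\Big)=O(2^{-n}|E|).$$
After the change, $\Phi_{q,j}$ equals $\psi_j(t-t_q)\phi(z-z_q)$ on the line $y=\ell_\tau(t)+z$. By \eqref{tree}, only points $p\in B(9T_\tau)$ contribute. Hence
\begin{equation}\label{frozen}
|\mathrm I|\ls2^{-n}|E|+\sum_\tau\int_{|z|\le6\cdot2^n}\int_{E_\tau}|\phi(z-z_q)|\,h^*_{\tau,z}(t_q)\,dq\,dz .
\end{equation}
Here $h^*_{\tau,z}:=\sup_{j_1\le j_2}|\sum_{j=j_1}^{j_2}h_j|$ and, with $\ell:=\ell_\tau+z$,
$$h_j(s):=\int_{B(9T_\tau)}b(p)\sum\nolimits^*_{k\in K_n(p),\,k\le j}\int\psi_k(t-t_p)\phi(\ell_p(t)-\ell(t))\psi_j(t-s)\,dt\,dp .$$

\emph{Step 4. The estimate on one line.} We claim that
\begin{equation}\label{hstar}
\|h^*_{\tau,z}\|_{L^2(\rr)}\ls4^{-n}|T_\tau|^{1/2}.
\end{equation}
Consider any measure on $\rr\times\zz$ which, for each $p\in B(9T_\tau)$, distributes a total variation $O(W_\ell(p))\,dp$ among the points $(t_p,k)$ with $k\ge a(p)$. By Lemma \ref{Lepack}, it satisfies the hypothesis of Lemma \ref{LeCar} with $\delta\ls4^{-n}$, and its total variation is $O(4^{-n}|T_\tau|)$. So both functions of Lemma \ref{LeCar} obey the bound in \eqref{hstar}. We show that $h^*_{\tau,z}$ is dominated by a fixed number of such functions.

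Apply \eqref{mom} with $\rho=\phi$ and $\chi=\psi_j(\cdot-s)$. Every term vanishes unless $|s-t_p|\le2^{j+1}$. By \eqref{pois}, the error terms, summed over $j\ge k$, are $O(\gamma_kW_\ell(p)P_k(s-t_p))$. They give a function of the first type in Lemma \ref{LeCar}.

The terms $c_k\psi_j(t_p-s)$ give a function of the second type, with the kernel $-\psi$ and the mass $b(p)c_k\,dp$ at $(t_p,k)$. The weight $1/2$ at $k=j$ changes these terms by $O(|c_k|P_k(s-t_p))$, which is again of the first type.

It remains to treat the first term in \eqref{mom}. The $k\in K_n(p)$ with $2^k|\Delta'|\le1$, if there are any, form an interval $a(p)\le k<e(p)$, and then $\phi(\Delta(t_p))=O(W_\ell(p))$. The integral in this term equals $-\psi_k*\psi_j(s-t_p)$, which is $O(2^{k-2j})$. The series
$$\Psi:=-\sum\nolimits^*_{k\le0}\psi_k*\psi$$
converges with all its derivatives to a function in $C_c^\infty(\rr)$ of mean value zero. For any integer $i\le j$,
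$$-\sum\nolimits^*_{i\le k\le j}\psi_k*\psi_j=\Psi_j+O\big(2^{i-2j}\one_{\{|\cdot|\le2^{j+1}\}}\big),$$
while the sum is empty for $i>j$. Take $i=a(p)$ and $i=e(p)$, and subtract. We obtain a function of the second type with the kernel $\Psi$, for the measure with the masses $b(p)\phi(\Delta(t_p))\,dp$ at $(t_p,a(p))$ and $-b(p)\phi(\Delta(t_p))\,dp$ at $(t_p,e(p))$. By \eqref{pois}, the errors give a function of the first type. This proves \eqref{hstar}.

\emph{Step 5. Summation.} By the Cauchy--Schwarz inequality and \eqref{hstar}, the term of \eqref{frozen} with index $\tau$ is at most a constant times
$$|E_\tau|^{1/2}\Big(\int_{|z|\le6\cdot2^n}\|h^*_{\tau,z}\|_{L^2}^2\,dz\Big)^{1/2}\ls8^{-n/2}|E_\tau|^{1/2}|T_\tau|^{1/2}.$$
By \eqref{tops} and the disjointness of the sets $E_\tau$, these terms add up to $O(2^{-n/2}|E|)$. This proves (i), and hence Proposition \ref{Prdec}.
\end{proof}

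\begin{proof}[Proof of Theorem \ref{ThL2}]
Let $X:=\bigcup_{n\ge1}X_{\eta_n}$, with $X_\eta$ from Theorem \ref{Thcov}. Then $|X|\ls|U|$.

First let $|b|\le\one_E$, and let $N:=\sum_{\tau\in\mathcal T_n}\one_{R_\tau}$. By Proposition \ref{Prdec}(iii), $\sum_\tau|R_\tau|\le\eta_n^{-1}|E|$. We have $|G_n|\le N^{7/8}(\sum_\tau|G_\tau|^8)^{1/8}$. Applying Theorem \ref{Thcov} to each of the three grids, we obtain, for an absolute constant $C$,
\begin{equation}\label{L4}
\int_\Gamma|G_n|^4\le\Big(\int_\Gamma N^7\Big)^{1/2}\Big(\sum_\tau\|G_\tau\|_{L^8}^8\Big)^{1/2}\ls2^{Cn}|E|.
\end{equation}
By (i) and the bound for the measure of the support, also
\begin{equation}\label{L43}
\|G_n\|_{L^{4/3}}\ls2^{Cn}|E|^{3/4}.
\end{equation}

For general $b$, let $b^*$ be its non-increasing rearrangement and $s_j:=b^*(2^j)$. We can write $b=\sum_{j\in\zz}s_jb_j$, where the $b_j$ are bounded by $1$ and are supported in disjoint subsets of $\{b\ne0\}$ of measure at most $2^j$. Moreover $\sum_j2^js_j^2\ls\|b\|_{L^2}^2$. Since $\mathcal G_w$ is continuous on $L^1$, Fatou's lemma allows us to assume that the sum is finite.

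Let $G_{j,n}$ be the functions given by Proposition \ref{Prdec} for $b_j$. For $i\le j$, we may apply (i) to both $G_{i,n}$ and $G_{j,n}$. We may also apply \eqref{L43} to the first and \eqref{L4} to the second. This gives
$$\int_\Gamma|G_{i,n}G_{j,n}|\ls2^{(i+j)/2}\min\{2^{-n/2},\,2^{2Cn-(j-i)/4}\}.$$
Consequently $\|\sum_js_jG_{j,n}\|_{L^2(\Gamma)}^2\ls n2^{-n/2}\|b\|_{L^2}^2$. Taking square roots and summing over $n$ proves Theorem \ref{ThL2}.
\end{proof}

\section{Sums of directional Hilbert transforms}\label{s5}

In this section, we prove the weak type estimate on which the applications rest. For $u\in\rr$, let
$$H_ug(t,y):=\mathrm{p.v.}\int_\rr g(t-s,y-us)\,\frac{ds}s .$$
The symbol of $H_u$ is $-i\pi\sgn(\xi_1+u\xi_2)$.

\begin{theorem}\label{Thsum}
Let $u_1,\ldots,u_J\in\rr$. Let $g_1,\ldots,g_J\in L^1(\rr^2)\cap L^2(\rr^2)$ have Fourier transforms vanishing on $\{\xi_2<0\}$. Then
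$$\Big\|\sum_{j=1}^JH_{u_j}g_j\Big\|_{WL^1}\ls\sum_{j=1}^J\|g_j\|_{L^1},$$
with a constant independent of $J$ and of the slopes.
\end{theorem}

We first prove a version for atoms. For $L\in\nn$, let $\kappa:=\sum_{|k|\le L}\psi_k$.

\begin{lemma}\label{Leslide}
For finitely many indices $i$, let $\lambda_i>0$ and $t_i,u_i\in\rr$, and let $a_i$ be an atom associated with $Y_i$. Then the function
$$F(t,y):=\sum_i\lambda_i\kappa(t-t_i)\,a_i(y-u_it)$$
satisfies $\|F\|_{WL^1}\ls\sum_i\lambda_i|Y_i|$, uniformly in $L$.
\end{lemma}

\begin{proof}
By homogeneity, it suffices to estimate $|\{|F|>1\}|$. Number the atoms so that $|Y_1|\ge|Y_2|\ge\cdots$.

We define sets $D_i\subset\rr$ by induction. Call $t$ \emph{vacant} for $i$ if $Y_i+u_it$ is disjoint from $Y_l+u_lt$ for every $l<i$ with $t\in D_l$. The points which are not vacant form a bounded set, which is a finite union of intervals. Hence there is $r_i>0$ such that
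$$D_i:=\{t:\ |t-t_i|<r_i,\ t\text{ is vacant for }i\}$$
has measure $\lambda_i$. The sets $U_i:=\{(t,y):t\in D_i,\ y-u_it\in Y_i\}$ are disjoint. They form a slope field $U$ with $|U|=\sum_i\lambda_i|Y_i|$. Define $\widetilde U$ in the same way with $7Y_i$ in place of $Y_i$, so that $|\widetilde U|\le7|U|$.

Suppose that $|t-t_i|<r_i$. Then either $t\in D_i$, or $Y_i+u_it$ meets an interval $Y_l+u_lt$ which is at least as long and has $t\in D_l$. In both cases, $a_i(y-u_it)=0$ unless $(t,y)\in\widetilde U$. Let
$$K_i:=\{k\in\zz:|k|\le L,\ 2^k\ge r_i\}\quad\text{and}\quad\kappa^i:=\sum_{k\in K_i}\psi_k .$$
Since $\kappa(s)=\kappa^i(s)$ for $|s|\ge r_i$, we may replace $\kappa$ by $\kappa^i$ in the $i$th term of $F$ without changing $F$ outside $\widetilde U$. Moreover,
$$\|\lambda_i\kappa^i(\cdot-t_i)-\kappa^i*\one_{D_i}\|_{L^1(\rr)}\ls\lambda_i\sum_{k\in K_i}2^{-k}r_i\ls\lambda_i .$$
Thus the function $G(t,y):=\sum_i(\kappa^i*\one_{D_i})(t)\,a_i(y-u_it)$ satisfies
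\begin{equation}\label{err}
\|F-G\|_{L^1(\rr^2\setminus\widetilde U)}\ls|U|.
\end{equation}

Let $A_i$ correspond to $a_i$ as in Definition \ref{Deatom}, with a common $w_0$. For $p\in U_i$, put $K(p):=K_i$ and $b_w(p):=A_i(y_p-u_it_p,w)$. Then $b_w(p)=0$ unless $w_0\le w\le\omega(p)$. By \eqref{Gw}, with $*_y$ denoting convolution in $y$,
$$G=\int_{w_0}^\infty\phi_w*_y\mathcal G_wb_w\,\frac{dw}w\quad\text{and}\quad\int_{w_0}^\infty\|b_w\|_{L^2}^2\,\frac{dw}w\le|U|.$$
Let $X$ be as in Theorem \ref{ThL2}, and let
$$\Gamma_w:=\big\{(t,y):\ |\{z:|z-y|<w,\ (t,z)\notin X\}|>0\big\}.$$
This set is $w$-close to $\rr^2\setminus X$. For almost every $(t,y)\notin X$, the point $y$ is a density point of the vertical section of $\rr^2\setminus X$, and then $\{t\}\times(y-w,y+w)\subset\Gamma_w$ for all $w$. So we may multiply $\mathcal G_wb_w$ by $\one_{\Gamma_w}$ without changing $G$ outside $X$. By \eqref{synth} and Theorem \ref{ThL2},
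$$\|G\|_{L^2(\rr^2\setminus X)}^2\ls\int_{w_0}^\infty\|\mathcal G_wb_w\|_{L^2(\Gamma_w)}^2\,\frac{dw}w\ls|U|.$$
Together with \eqref{err}, Chebyshev's inequality and $|\widetilde U|+|X|\ls|U|$, this shows that $|\{|F|>1\}|\ls|U|$. The lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thsum}]
Bounds in $WL^1$ pass to limits in measure. Since the truncated Hilbert transforms converge in $L^2$, we may replace the kernel $1/s$ by $\kappa$. With $\widetilde g_j(s,z):=g_j(s,z+u_js)$, the $j$th term becomes
$$\int_\rr\kappa(t-s)\,\widetilde g_j(s,y-u_jt)\,ds .$$
Translation is continuous in $L^1$, so this function is a limit in $L^1(\rr^2)$ of finite sums
$$\sum_I\kappa(t-t_I)\,g_{j,I}(y-u_jt),\qquad g_{j,I}:=\int_I\widetilde g_j(s,\cdot)\,ds,$$
where the intervals $I$ are disjoint and $t_I\in I$. Each $g_{j,I}$ is integrable and has spectrum in $[0,\infty)$. Hence
$$\sum_I\|g_{j,I}\|_{H^1(\rr)}\ls\sum_I\|g_{j,I}\|_{L^1(\rr)}\le\|g_j\|_{L^1(\rr^2)}.$$
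Approximate each $g_{j,I}$ by Lemma \ref{Leatom}, and apply Lemma \ref{Leslide} to all the resulting atoms together. This proves Theorem \ref{Thsum}.
\end{proof}

\section{Applications to Calder\'on--Zygmund operators}\label{s6}

In this section, we deduce the results stated in Section \ref{s1}.

\subsection{Homogeneous multipliers of bounded variation}

For a function $m$ on $\rr^2\setminus\{0\}$ which is homogeneous of degree zero, let $\|m\|_{BV}$ be the sum of the supremum norm and the total variation of its restriction to $\sph^1$. For $f\in H^1(\rr^2)$, the function $m\widehat f$ is then bounded. We let $T_mf$ be the tempered distribution with this Fourier transform.

\begin{theorem}\label{Thmain}
There is an absolute constant $C$ such that, for any finite or infinite sequences of such symbols $m_j$ and of functions $f_j\in H^1(\rr^2)$,
$$\Big\|\sum_jT_{m_j}f_j\Big\|_{WH^1(\rr^2)}\le C\sum_j\|m_j\|_{BV}\|f_j\|_{H^1(\rr^2)}$$
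whenever the right-hand side is finite. For finite sums with $f_j\in H^1\cap L^2$, the same bound holds in $WL^1(\rr^2)$. In particular, each $T_m$ extends to a bounded operator from $H^1(\rr^2)$ to $WL^1(\rr^2)$.
\end{theorem}

\begin{proof}
We begin with the bound in $WL^1$. Take a smooth partition of unity, homogeneous of degree zero, subordinate to the rotations of the cone $\{|\xi_1|<2\xi_2\}$ by multiples of $\pi/2$. It suffices to treat the member $\beta$ supported in this cone. Smooth homogeneous multipliers are bounded on $H^1$, so $g_j:=T_\beta f_j$ satisfies $\|g_j\|_{L^1}\ls\|f_j\|_{H^1}$. Also $\widehat{g_j}$ vanishes for $\xi_2<0$.

On the cone we have $m_j(\xi)=m_j(\xi_1/\xi_2,1)$. The function $s\mapsto m_j(s,1)$ has bounded variation on $[-2,2]$. It is therefore the bounded almost everywhere limit of step functions
$$c_j+\sum_lc_{j,l}\sgn(s+u_{j,l}),\qquad|c_j|+\sum_l|c_{j,l}|\ls\|m_j\|_{BV}.$$
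Hence $\sum_jT_{m_j}g_j$ is a limit in $L^2$ of finite sums
$$\sum_jc_jg_j+\frac i\pi\sum_{j,l}H_{u_{j,l}}(c_{j,l}g_j).$$
The first sum is bounded in $L^1$ and the second is bounded by Theorem \ref{Thsum}. This gives the bound in $WL^1$.

Apply this bound also to the functions $R_1f_j$ and to the functions $R_2f_j$. The Riesz transforms commute with $T_{m_j}$ and are bounded on $H^1$. Thus Lemma \ref{LeRiesz} gives the bound in $WH^1$ for finite sums with $f_j\in H^1\cap L^2$.

In the general case, truncate the sum and approximate each $f_j$ in $H^1$ by functions in $H^1\cap L^2$. The Fourier transforms of the sums converge uniformly, so their convolutions with any Schwartz function converge pointwise. Fatou's lemma, applied to the level sets of the radial maximal function, completes the proof.
\end{proof}

\subsection{Rough kernels}

We identify $\sph^1$ with $\rr/2\pi\zz$. Let $\widetilde\Omega$ denote the conjugate function of $\Omega$, and let $\|\Omega\|_{H^1(\sph^1)}:=\|\Omega\|_{L^1}+\|\widetilde\Omega\|_{L^1}$.

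\begin{theorem}\label{ThCZ}
Let $\Omega\in L^1(\sph^1)$ have mean value zero, and assume that its even part $\Omega_e$ belongs to $H^1(\sph^1)$. Then $T_\Omega$ extends from $H^1\cap L^2$ to a bounded operator from $H^1(\rr^2)$ to $WH^1(\rr^2)$, and from $H^1(\rr^2)$ to $WL^1(\rr^2)$. Both norms are at most
$$C\left[\|\Omega_o\|_{L^1(\sph^1)}+\|\Omega_e\|_{H^1(\sph^1)}\right],$$
where $C$ is an absolute constant. This applies to every odd $\Omega\in L^1(\sph^1)$, and to every $\Omega\in H^1(\sph^1)$ with mean value zero.
\end{theorem}

\begin{proof}
The symbol $m$ of $T_\Omega$ is homogeneous of degree zero, and its restriction to the circle has the Fourier series
$$2\pi\sum_{k\ne0}\frac{(-i)^{|k|}}{|k|}\widehat\Omega(k)e^{ik\theta};$$
see \cite[Chapter III, \S3]{St}. The number $\sgn(k)(-i)^{|k|}$ equals $(-i)^k$ for odd $k$, and $\sgn(k)(-i)^k$ for even $k$. Hence
$$m'(\theta)=2\pi i\big(\Omega_o+i\widetilde{\Omega_e}\big)(\theta-\pi/2)$$
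in the sense of distributions. Since $m$ has mean value zero, $\|m\|_{BV}\ls\|\Omega_o\|_{L^1}+\|\Omega_e\|_{H^1}$. Now apply Theorem \ref{Thmain}.
\end{proof}

\subsection{Sharpness of the target}

Since $|F|\le\mathcal NF$ almost everywhere for $F\in L^2$, the following result excludes as targets both the Lorentz spaces and the Hardy--Lorentz spaces with finite second index.

\begin{proposition}\label{Prsharp}
For any $q\in(0,\infty)$, there are an odd $\Omega\in L^1(\sph^1)$ and a Schwartz function $f\in H^1(\rr^2)$ such that $T_\Omega f\notin L^{1,q}(\rr^2)$.
\end{proposition}

\begin{proof}
Take $\widehat f\in C_c^\infty(\rr^2\setminus\{0\})$ with $\widehat f(0,1)\ne0$. As $t\to\infty$, the function $tH_0f(t,y)$ tends to $\int f(s,y)\,ds$ locally uniformly in $y$, and this limit is not identically zero. Hence $|\{|H_0f|>\alpha\}|\ge c/\alpha$ for small $\alpha$, and $H_0f\notin L^{1,q}$.

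Suppose that $T_\Omega f\in L^{1,q}$ for all odd $\Omega\in L^1(\sph^1)$. The map $\Omega\mapsto T_\Omega f$ is continuous into $L^2$. By the closed graph theorem, $\|T_\Omega f\|_{L^{1,q}}\le C\|\Omega\|_{L^1}$. Let $\Omega$ run through the differences of an approximate identity at $(1,0)$ and its antipodal image. Then $T_\Omega f\to H_0f$ in $L^2$, and Fatou's lemma gives $H_0f\in L^{1,q}$. This contradiction proves the proposition.
\end{proof}

\end{document}
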